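\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{cor}[thr]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\newtheorem*{thE}{Theorem E}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Al}{\mathcal{X}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SL}{\mathrm{SL}_2(\RR)}
\newcommand{\PSL}{\mathrm{PSL}_2(\RR)}

\begin{document}

\title{\sc Asymptotic geometry of almost every semigroup in products of hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The theory of limit cones rests on the fact that the translation vector is almost additive along words in isometries which play ping-pong. We show that for semigroups acting on a product of hyperbolic planes and complex hyperbolic spaces, ping-pong can be dropped at the price of a null set. For almost every tuple of isometries, elliptic components being allowed, the translation vector of $a_{i_1}^{k_1}\cdots a_{i_n}^{k_n}$ is additive up to an error $O(\sum_j\log(1+k_j))$. This order is optimal.

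For a single hyperbolic plane this proves the conjecture of Bochi and Fayad that almost every hyperbolic--elliptic pair in $\SL$ resists impurities. For a fixed hyperbolic matrix, the exceptional rotation angles even have Hausdorff dimension zero. For several factors we obtain a set of positive measure of free undistorted semigroups in $\PSL^r$ with dense projections to all proper subproducts, which settles a semigroup version of a question of Benoist. We also show that for $r\ge3$ the limit cone is discontinuous on a set of generators of positive measure.
\end{abstract}

\section{Introduction}

In \cite{Li} G.~Link carried the theory of limit cones and exponents of growth, due to Y.~Benoist \cite{Be} and J.-F.~Quint \cite{Qu} for semi-simple Lie groups, over to products of rank one Hadamard spaces. Her proofs of the convexity of the limit cone and of the positivity of the exponent of growth come from one estimate (\cite[Propositions~2.7 and~6.3]{Li}). If $a_1,a_2$ are high powers of isometries which are rank one and independent in every factor, then the vector $L$ of translation lengths satisfies
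\begin{equation}\label{schottky}
\Big\Vert L\big(a_{i_1}^{k_1}\cdots a_{i_n}^{k_n}\big)-\sum_{j=1}^n k_jL(a_{i_j})\Big\Vert\le C n\qquad(k_j\ge1).
\end{equation}
This is proved by playing ping-pong in each factor separately. So it only concerns groups all of whose projections are discrete, and it says nothing once a generator is elliptic in some factor.

Two well-known problems lie in this excluded case. Benoist asked whether a free group can act properly discontinuously on $\HH^2\times\HH^2$ with dense projections to both factors (see \cite[Section~3.1]{BFMV}). The second problem concerns a single plane. A pair $A,B\in\SL$, with $A$ hyperbolic and $B$ elliptic, \emph{resists impurities} if there are $\varepsilon,c>0$ such that every product of $N$ factors $A$ and $B$, at most $\varepsilon N$ of them equal to $B$, has norm at least $e^{cN}$. A Baire generic pair does not resist. The conjecture of J.~Bochi and B.~Fayad (\cite{BF}; see \cite{BM} for this formulation) states that almost every pair does. Fayad and Krikorian \cite{FK} proved exponential growth with $N^\alpha$, $\alpha<1/2$, in place of $\varepsilon N$. The best earlier result known to me is due to Avila and Roblin \cite{AR}, who allow $o\big(N/(\log N\log\log N)\big)$ impurities.

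In this article we prove a version of (\ref{schottky}) for almost all generators. Let $X=X_1\times\cdots\times X_r$, where $X_i$ is the complex hyperbolic space of complex dimension $p_i\ge1$; for $p_i=1$ this is the real hyperbolic plane. Let $G=\prod_i\mathrm{PU}(p_i,1)$, endowed with a Haar measure, and fix $o\in X$. As in \cite{Li}, the \emph{translation vector} $L(\gamma)\in\RR^r_{\ge0}$ of $\gamma\in G$ has the coordinates $l_i(\gamma)=\inf_{x\in X_i}d_i(x,\gamma_ix)$, and the \emph{distance vector} $H(o,\gamma o)$ has the coordinates $d_i(o_i,\gamma_io_i)$. Our main result is

\begin{thA}
Let $m\ge2$ and $a_1\in G$. For almost every $(a_2,\dots,a_m)\in G^{m-1}$ there exists $C>0$ such that every word $\gamma=a_{i_1}^{k_1}\cdots a_{i_n}^{k_n}$ with $n\ge 1$ and $k_j\ge1$ satisfies
\[
\Big\Vert L(\gamma)-\sum_{j=1}^nk_jL(a_{i_j})\Big\Vert\le C\sum_{j=1}^n\log(1+k_j).
\]
The same holds with $H(o,\gamma o)$ in place of $L(\gamma)$.
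\end{thA}

Nothing is assumed about the type of the generators, their fixed points, or discreteness. The logarithms cannot be avoided (see the end of Section~\ref{prelim}). For one hyperbolic plane we get the Bochi--Fayad conjecture in a strong form:

\begin{thB}
Let $A\in\SL$ have spectral radius $\lambda>1$, and let $B$ be the rotation matrix of angle $2\pi\theta$. For all $\theta$ outside a set of Hausdorff dimension zero there exists $C>0$ with the following property. If $0<\varepsilon\le\frac12$, then every product of $N$ factors $A$ and $B$, at most $\varepsilon N$ of them equal to $B$, has spectral radius at least
\[
\exp\Big(N\big(\log\lambda-C\varepsilon\log\tfrac1\varepsilon\big)\Big).
\]
The same conclusion holds for almost every $B\in\SL$.
\end{thB}

We next turn to products. The \emph{limit cone} $\ell_\Gamma$ of a semigroup $\Gamma\subset G$ is the closure of the union of the half-lines spanned by the vectors $L(\gamma)$, $\gamma\in\Gamma$. We call a semigroup with given generators \emph{undistorted} if there is $c>0$ such that $\Vert L(\gamma)\Vert\ge cn$ for every product $\gamma$ of $n$ generators. Then also $d(o,\gamma o)\ge cn$, so each ball contains only finitely many orbit points. The following statement extends the construction of free semigroups in \cite[Proposition~6.3]{Li} to generators which may be singular.

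\begin{thC}
For almost every $(a_1,\dots,a_m)\in G^m$ with $L(a_i)\neq0$ for all $i$, the following holds. Let $\mathcal C$ be the convex cone spanned by the vectors $L(a_i)$, and let $\Gamma_N$ be the semigroup generated by $a_1^N,\dots,a_m^N$. For large $N$ the semigroup $\Gamma_N$ is free and undistorted, $\ell_{\Gamma_N}$ contains $\mathcal C$, and every unit vector of $\ell_{\Gamma_N}$ is at distance $O(\frac{\log N}{N})$ from $\mathcal C$.
\end{thC}

Now let $G=\PSL^r$ with $r\ge2$. Let $\mathcal U\subset G^r$ be the open set of tuples $(a_1,\dots,a_r)$ such that $a_i$ is hyperbolic in the $i$-th factor and elliptic in all others.

\begin{thD}
The tuples in $\mathcal U$ which generate an undistorted semigroup form a meagre set of positive measure. Almost all of these semigroups are free, have limit cone $\RR^r_{\ge0}$, and project densely to every proper subproduct of $G$.
\end{thD}

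So Benoist's question has a positive answer for semigroups, on a set of positive measure, although none of these examples is stable under perturbation.

Asymptotic invariants of a finite set of matrices vary continuously under a domination hypothesis, and can jump without it (\cite{BM}, \cite{BS}). Our last result shows that such jumps are not negligible. We compare cones by the Hausdorff distance between their sets of unit vectors. The \emph{lower spectral radius} of a pair of matrices is the infimum of $\rho(w)^{1/n}$ over all $n\ge1$ and all products $w$ of $n$ of them, where $\rho$ denotes the spectral radius.

\begin{thE}
For $G=\PSL^r$ with $r\ge3$, the limit cone of the semigroup generated by $(a,b)\in G^2$ is discontinuous at every point of a set of positive measure. The same is true for the lower spectral radius on $\mathrm{GL}_2^+(\RR)^2$.
\end{thE}

The link between the second statement and the Bochi--Fayad conjecture is due to Bochi and Morris \cite{BM}. I stress that the positivity of the exponents $k_j$ is used in an essential way: Benoist's question for \emph{groups} is not answered here.

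For the proof we rotate the generators by a common angle $\theta$. Each word then gives a polynomial in $e^{2\pi i\theta}$ without zeros in the unit disc. This is Herman's device \cite{He}, in the form used by Avila and Bochi \cite{AB}. By a Thouless formula (compare \cite{Si}), the error in Theorem~A is a logarithmic potential, and this potential is bounded by a sum over all scales of the number of ``resonant'' subwords. These ingredients are classical. A union bound controls each single scale, but the sum of these bounds diverges. The new ingredient is Proposition~\ref{key}. There we weight each word by its resonances at all coarser scales, and we show that the pressure of these weights stays bounded. Parameters are discarded scale by scale, in the spirit of Benedicks and Carleson \cite{BC}.

Section~\ref{prelim} collects elementary facts on $\U(p,q)$, and Section~\ref{monotone} attaches a measure on the circle to each word. Section~\ref{resonant} contains the key proposition. In Section~\ref{additivity} we prove Theorems~A and~B, together with a version for all groups $\U(p,q)$. Theorems~C, D and~E are deduced in Section~\ref{cone}.

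\section{Preliminaries}\label{prelim}

Fix $p\ge q\ge1$, and let $\U(p,q)$ be the unitary group of the form $Q(x,y)=|x|^2-|y|^2$ on $\CC^p\oplus\CC^q$. It is closed under taking adjoints. We write a matrix $M$ of size $p+q$ in blocks $M_{11},M_{12},M_{21},M_{22}$ according to this splitting. Let $\Vert M\Vert_q$ be the operator norm of $\Lambda^qM$, and put
\[
f(M):=\det M_{22},\qquad \chi(M):=\log\rho(\Lambda^qM)=\lim_{N\to\infty}\tfrac1N\log\Vert M^N\Vert_q .
\]
The function $\chi$ is continuous with values in $[-\infty,\infty)$ and invariant under conjugation. We have $\chi(M^k)=k\chi(M)$ and $\chi(M)\le\log\Vert M\Vert_q$. Since $f(M)$ is an entry of $\Lambda^qM$, also $|f(M)|\le\Vert M\Vert_q$.

\begin{lem}\label{kak}
Let $g\in\U(p,q)$. Then
\begin{enumerate}
\item[(a)] $|f(g)|\ge2^{-q}\Vert g\Vert_q$,
\item[(b)] there is $c>0$ with $\log\Vert g^k\Vert_q\le k\chi(g)+c\log(1+k)$ for all $k\ge1$.
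\end{enumerate}
\end{lem}

\begin{proof}
By the Cartan decomposition, $g$ is, up to left and right multiplication by $\U(p)\times\U(q)$, a direct sum of an identity matrix and $q$ blocks
$\left(\begin{smallmatrix}\cosh t_i&\sinh t_i\\ \sinh t_i&\cosh t_i\end{smallmatrix}\right)$ with $t_i\ge0$. Hence $\Vert g\Vert_q=\prod e^{t_i}$ and $|f(g)|=\prod\cosh t_i$, which gives (a). Part (b) follows from the Jordan normal form of $\Lambda^qg$.
\end{proof}

For $q=1$ the group $\U(p,1)$ acts on complex hyperbolic space, realized as the unit ball with centre $o$. We normalize the holomorphic curvature to be $-1$. Then displacement and translation length are given by
\begin{equation}\label{dictionary}
d(o,go)=2\log\Vert g\Vert_1,\qquad l(g)=2\chi(g).
\end{equation}
The Cayley transform identifies $\SL$ with $\mathrm{SU}(1,1)$.

The next lemma is the source of all exceptional behaviour.

\begin{lem}\label{accident}
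Let $a\in\PSL$ be hyperbolic, with attractive and repulsive fixed points $a^+$ and $a^-$.
\begin{enumerate}
\item[(a)] Let $g\in\PSL$. If $ga^+=a^-$, then $ga^n$ is elliptic for large $n$. Otherwise $l(ga^n)=n\,l(a)+O(1)$.
\item[(b)] Every elliptic $b$ is a limit of elliptic elements $b'$ with the same centre such that $b'^ka^+=a^-$ for some $k=k(b')\ge1$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $a=\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$, and let $\alpha,\delta$ be the diagonal entries of $g$. The trace of $ga^n$ is $\alpha\lambda^n+\delta\lambda^{-n}$, and $\alpha=0$ if and only if $ga^+=a^-$. This proves (a). For (b), let $\varphi_0$ be the angle from $a^+$ to $a^-$ seen from the centre of $b$. The angles $\varphi$ with $k\varphi\equiv\varphi_0$ for some $k\ge1$ are dense in the circle.
\end{proof}

\begin{rmk}
Let $b$ be an irrational rotation. For infinitely many $K$ there is $1\le k\le K$ such that $b^ka^+$ lies within $O(1/K)$ of $a^-$. If $\lambda^n\asymp K$, then $b^ka^n$ has bounded trace. For this word the error in Theorem~A is $2\log K+O(1)$, while $\log(1+k)+\log(1+n)=O(\log K)$. So the order of the error is optimal.
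\end{rmk}

\section{Monotone products}\label{monotone}

Let $\TT=\RR/\ZZ$, $e(t):=e^{2\pi it}$, and
\[
D(z):=\begin{pmatrix}z\,\mathrm{Id}_p&0\\0&\mathrm{Id}_q\end{pmatrix},\qquad R_\theta:=D(e(\theta))\in\U(p,q).
\]
A \emph{monotone product} is a matrix polynomial $M(z)$, given as a finite product of constant elements of $\U(p,q)$ and of factors $D(z)$. We denote by $d(M)$ the number of factors $D(z)$. Then $f_M(z):=f(M(z))$ is a polynomial of degree at most $q\,d(M)$.

\begin{lem}\label{contract}
If $M$ is a monotone product and $|z|\le1$, then $M_{22}(z)$ is invertible, and $M_{12}M_{22}^{-1}$ and $M_{22}^{-1}M_{21}$ have norm less than $1$ at $z$.
\end{lem}

\begin{proof}
No factor of $M(z)$ increases $Q$. Applying this to a vector $(0,y)$ gives $|M_{12}y|^2+|y|^2\le|M_{22}y|^2$. Hence $M_{22}$ is invertible and $\Vert M_{12}M_{22}^{-1}\Vert<1$. The adjoint $M(z)^*$ is a monotone product evaluated at $\bar z$, and the same inequality for it gives the last claim.
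\end{proof}

We can therefore write
\[
f_M(z)=f_M(0)\prod_{j=1}^{q\,d(M)}(1-\bar b_jz)\qquad\text{with }f_M(0)\ne0,\ |b_j|<1,
\]
where some $b_j$ may vanish. We define a positive measure on $\TT$, the \emph{density of states} of $M$, by
\[
d\mu_M(t):=\frac1q\sum_{j}\frac{1-|b_j|^2}{|e(t)-b_j|^2}\,dt .
\]

\begin{lem}\label{dos}
Let $M$ and $M'$ be monotone products.
\begin{enumerate}
\item[(a)] The total mass of $\mu_M$ is $d(M)$.
\item[(b)] For $|z|<1$ we have $\ \log|f_M(z)|=\log|f_M(0)|+q\int_\TT\log|e(t)-z|\,d\mu_M(t)$.
\item[(c)] $|\mu_{MM'}(I)-\mu_M(I)-\mu_{M'}(I)|\le1$ for every arc $I\subset\TT$.
\item[(d)] If $M$ ends or $M'$ begins with a factor $D(z)$, then $f_{MM'}(0)=f_M(0)f_{M'}(0)$.
\end{enumerate}
\end{lem}

\begin{proof}
The $j$-th summand is the harmonic measure of the point $b_j$. This gives (a). It also gives (b), because $\zeta\mapsto\log|1-\bar\zeta z|$ is harmonic near the closed unit disc.

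The $j$-th summand also equals $1-\frac1\pi\frac{d}{dt}\arg(1-\bar b_je(t))$. So if $\Delta_I$ denotes the increment along $I$, then
\[
\mu_M(I)=d(M)\,|I|-\frac1{q\pi}\,\Delta_I\arg f_M(e(t)).
\]
From $(MM')_{22}=M_{21}M'_{12}+M_{22}M'_{22}$ we get
\[
f_{MM'}=f_M\,f_{M'}\,\det(\mathrm{Id}+S),\qquad S:=M_{22}^{-1}M_{21}\,M'_{12}M_{22}'^{-1}.
\]
By Lemma~\ref{contract}, $\Vert S\Vert<1$ on the closed disc. Thus $\mathrm{Im}\,\mathrm{tr}\log(\mathrm{Id}+S)$ is a continuous argument of $\det(\mathrm{Id}+S)$ with values in $(-q\pi/2,q\pi/2)$. Since $d$ is additive, (c) follows. In case (d) we have $M_{21}(0)=0$ or $M'_{12}(0)=0$, so $S(0)=0$.
\end{proof}

\section{The key result on resonant subwords}\label{resonant}

This section is purely combinatorial. Let $\Al$ be a countable alphabet, $\omega:\Al\to(0,1]$ a probability vector, and $d:\Al\to[0,\infty)$ a function with
\begin{equation}\label{moment}
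E:=\sum_{x\in\Al}\omega(x)d(x)<\infty .
\end{equation}
For a word $w=x_1\cdots x_n$ we put $|w|=n$, $\omega(w)=\prod\omega(x_j)$ and $d(w)=\sum d(x_j)$. Suppose that for each non-empty word $u$ we are given a positive Borel measure $\mu_u$ on $\TT$ of mass at most $d(u)$.

For an arc $I$, we call $u$ \emph{$I$-resonant} if $\mu_u(I)\ge1$. Let $N_w(I)$ be the largest number of non-overlapping $I$-resonant subwords of $w$, where a subword is a block of consecutive letters. Then $N_w(I)$ is monotone in $I$ and at most $|w|$. At most one of the subwords can straddle a given cut, so
\begin{equation}\label{quasi}
N_w(I)+N_{w'}(I)\le N_{ww'}(I)\le N_w(I)+N_{w'}(I)+1 .
\end{equation}
We write $B(\theta,s)\subset\TT$ for the open arc of radius $s$ centred at $\theta$.

\begin{prp}\label{key}
For every $\theta\in\TT$ outside a set of Hausdorff dimension zero there exists $C>0$ such that all words $w$ satisfy
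\[
\int_0^{1/2}N_w\big(B(\theta,s)\big)\,\frac{ds}{s}\ \le\ C\Big(|w|+\log\frac1{\omega(w)}\Big).
\]
\end{prp}

\begin{proof}
Fix an integer $T\ge4$. It suffices to show that the set of $\theta$ for which no such $C$ exists has dimension at most $3/T$.

Put $\kappa:=1/(10T)$ and $h_k:=T^k$ for $k\ge0$. Let $\mathcal D_k$ be the partition of $\TT$ into half-open dyadic arcs of length $2^{-h_k}$. For $J\in\mathcal D_k$ let $J^*$ be the union of $J$ and its two neighbours. Given $\theta$, let $J_k\in\mathcal D_k$ be the arc containing it, and set
\[
F_k(w):=\sum_{j=0}^kh_j\,N_w(J_j^*).
\]
This function depends on $\theta$ only through $J_k$. For $2^{-h_{j+1}}<s\le2^{-h_j}$ we have $B(\theta,s)\subset J_j^*$, and the integral of $ds/s$ over this range is at most $Th_j$. Hence
\begin{equation}\label{intF}
\int_0^{1/2}N_w\big(B(\theta,s)\big)\,\frac{ds}s\le T\sup_kF_k(w).
\end{equation}

\smallskip\noindent\emph{Step 1: the pressure.}
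Fix $k$ and $J_k$, and abbreviate $h:=h_k$ and $\beta:=e^{h/10}=e^{\kappa Th}$. Since $\sum_{j\le k}h_j\le2h\le Th$, we get from (\ref{quasi})
\[
e^{\kappa F_k(w)}e^{\kappa F_k(w')}\le e^{\kappa F_k(ww')}\le\beta\,e^{\kappa F_k(w)}e^{\kappa F_k(w')}.
\]
Also $1\le e^{\kappa F_k(w)}\le\beta^{|w|}$. So the sums
\[
Z_k(n):=\sum_{|w|=n}\omega(w)\,e^{\kappa F_k(w)}
\]
lie in $[1,\beta^n]$, the sequence $Z_k(n)$ is supermultiplicative, and $\beta Z_k(n)$ is submultiplicative. By Fekete's lemma the limit $P_k:=\lim\frac1n\log Z_k(n)\in[0,\infty)$ exists, and
\begin{equation}\label{fekete}
Z_k(n)\le e^{nP_k}\le\beta Z_k(n)\qquad\text{for all }n.
\end{equation}
Keeping a single term of the sum gives
\[
\kappa F_k(w)\le P_k|w|+\log\frac1{\omega(w)} .
\]
In view of (\ref{intF}), the conclusion of the proposition holds at $\theta$ as soon as the sequence $(P_k)$ is bounded.

We will use the normalized weights $\pi(w):=\omega(w)e^{\kappa F_k(w)-P_k|w|}$. They depend only on $J_k$, equal $1$ on the empty word, and satisfy
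\begin{equation}\label{weights}
\sum_{|w|=n}\pi(w)\le1,\qquad\pi(ww')\le\beta\,\pi(w)\pi(w'),\qquad\pi(x)\le\beta\,\omega(x)\ \ (x\in\Al).
\end{equation}

\smallskip\noindent\emph{Step 2: discarding parameters.}
Put $n:=h^2$. Cutting a word before and after one of its letters, we get from (\ref{weights}) and (\ref{moment}) that $\sum_{|u|=j}\pi(u)d(u)\le j\beta^3E$. Hence
\[
\sum_{1\le|u|\le n}\pi(u)d(u)\le n^2\beta^3E .
\]
For an arc $J\in\mathcal D_{k+1}$ contained in $J_k$ let
\[
Y(J):=\sum\big\{\pi(u):\ 1\le|u|\le n,\ u\text{ is $J^*$-resonant}\big\},
\]
and call $J$ \emph{bad} if $Y(J)>2^{-h}$. Each point of $\TT$ lies in at most three of the arcs $J^*$. So a word $u$ is $J^*$-resonant for at most $3d(u)$ arcs $J$, and therefore
\[
\sum_{J\subset J_k}Y(J)\le3n^2\beta^3E .
\]
Since $\beta^3=e^{3h/10}$ and $3/10<\log2$, the right-hand side is at most $2^h$ for all large $k$, independently of $J_k$. Then $J_k$ contains at most $4^h$ bad arcs.

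Letting $J_k$ run through the $2^h$ arcs of $\mathcal D_k$, we see that $\mathcal D_{k+1}$ contains at most $8^{h_k}$ bad arcs, each of length $2^{-Th_k}$. The series $\sum_k8^{h_k}2^{-sTh_k}$ converges for $s>3/T$. So the set of points lying in infinitely many bad arcs has Hausdorff dimension at most $3/T$.

\smallskip\noindent\emph{Step 3: the pressure stays bounded.}
Let $\theta$ lie outside this set, and let $k$ be so large that $J_{k+1}$ is not bad and
\begin{equation}\label{small}
(n+1)\,\beta^3\,2^{-h}\le\tfrac12 .
\end{equation}
Consider a word $w$ of length $n$, and let $t:=N_w(J_{k+1}^*)$. We can write
\[
w=v_0u_1v_1\cdots u_tv_t,
\]
where the $u_i$ are $J^*_{k+1}$-resonant and the $v_i$ may be empty. We have $F_{k+1}(w)=F_k(w)+Tht$. So (\ref{weights}), applied to the $2t$ cuts, yields
\[
\omega(w)\,e^{\kappa F_{k+1}(w)-nP_k}=\beta^t\,\pi(w)\le\beta^{3t}\prod_{i=1}^t\pi(u_i)\prod_{i=0}^t\pi(v_i).
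\]
We sum over $t$ and over all choices of the $u_i$ and $v_i$ of length at most $n$. The sum over each $u_i$ is $Y(J_{k+1})\le2^{-h}$. The sum over each $v_i$ is at most $n+1$ by (\ref{weights}). Using (\ref{small}) we obtain
\[
e^{-nP_k}Z_{k+1}(n)\le\sum_{t\ge0}(n+1)^{t+1}\beta^{3t}2^{-ht}\le2(n+1).
\]
At stage $k+1$, inequality (\ref{fekete}) reads $e^{nP_{k+1}}\le e^{Th/10}Z_{k+1}(n)$. Since $n=h_k^2$, it follows that
\[
P_{k+1}-P_k\le\frac{Th_k/10+\log(2h_k^2+2)}{h_k^2}.
\]
The right-hand side is summable in $k$. Hence $(P_k)$ is bounded.
\end{proof}

\section{Almost additivity of the translation vector}\label{additivity}

We now let $\Al$ be a countable family of monotone products, $d(x)$ the number of factors $D(z)$ in $x$, and $\omega$ a positive probability vector satisfying (\ref{moment}). A word $w=x_1\cdots x_n$ defines the monotone product $w(z)=x_1(z)\cdots x_n(z)$, and $\mu_w$ is its density of states. By Lemma~\ref{dos}~(a) we are in the setting of Section~\ref{resonant}. We put
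\[
\nu_w:=\mu_w-\sum_{j=1}^n\mu_{x_j},
\]
which is a signed measure of total mass zero.

\begin{lem}\label{excess}
For every word $w$ and every arc $I$ we have $\nu_w(I)\le3N_w(I)+1$.
\end{lem}

\begin{proof}
Remove from $w$ its shortest $I$-resonant prefix, and repeat this as long as possible. This gives a decomposition
\[
w=v_1y_1\,v_2y_2\cdots v_ty_t\,v_{t+1},
\]
where the $y_i$ are letters, each $v_iy_i$ is $I$-resonant, and each $v_i$ is empty or satisfies $\mu_{v_i}(I)<1$. In particular $t\le N_w(I)$. Applying Lemma~\ref{dos}~(c) to the at most $2t$ cuts, we find
\[
\mu_w(I)\le(t+1)+\sum_{i=1}^t\mu_{y_i}(I)+2t .
\]
The $y_i$ occur at distinct places of $w$, and all measures $\mu_{x_j}$ are positive. The claim follows.
\end{proof}

We call $w=x_1\cdots x_n$ \emph{admissible} if for each $j$ modulo $n$ the product $x_j$ ends, or the product $x_{j+1}$ begins, with a factor $D(z)$. Powers of admissible words are admissible.

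\begin{thr}\label{general}
For every $\theta$ outside a set of Hausdorff dimension zero there exists $C>0$ such that every admissible word $w=x_1\cdots x_n$ satisfies
\[
\chi\big(w(e(\theta))\big)\ \ge\ \sum_{j=1}^n\log\big\Vert x_j(e(\theta))\big\Vert_q-C\sum_{j=1}^n\Big(1+\log\frac1{\omega(x_j)}\Big).
\]
\end{thr}

\begin{proof}
Let $\theta$ and $C_0$ satisfy the conclusion of Proposition~\ref{key}, and abbreviate $\sigma(w):=|w|+\log(1/\omega(w))$. Fix $0<\varrho<1$ and put $z:=\varrho\,e(\theta)$. The even function $\phi(s):=\log|e(s)-\varrho|$ satisfies
\[
0\le\phi'(s)=\frac{4\pi\varrho\sin\pi s\,\cos\pi s}{(1-\varrho)^2+4\varrho\sin^2\pi s}\le\pi\cot\pi s\le\frac1s\qquad\text{for }0<s\le\tfrac12 .
\]
Since $w$ is admissible, Lemma~\ref{dos}~(d) gives $f_w(0)=\prod_jf_{x_j}(0)$. Lemma~\ref{dos}~(b), the equality $\nu_w(\TT)=0$ and Fubini's theorem now give
\begin{align*}
\sum_{j=1}^n\log|f_{x_j}(z)|-\log|f_w(z)|&=q\int_\TT\big(\phi(\tfrac12)-\phi(t-\theta)\big)\,d\nu_w(t)\\
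&=q\int_0^{1/2}\nu_w\big(B(\theta,s)\big)\,\phi'(s)\,ds .
\end{align*}
By Lemma~\ref{excess} and Proposition~\ref{key}, the last expression is at most
\[
3qC_0\,\sigma(w)+q\log\frac{1+\varrho}{1-\varrho}.
\]
We apply this inequality to $w^N$. Note that $\sigma(w^N)=N\sigma(w)$ and $|f_{w^N}(z)|\le\Vert w(z)^N\Vert_q$. Dividing by $N$ and letting $N\to\infty$ removes the term depending on $\varrho$, and we are left with
\[
\chi(w(z))\ge\sum_{j=1}^n\log|f_{x_j}(z)|-3qC_0\,\sigma(w).
\]
Both sides are continuous in $z$, so we may let $\varrho\to1$. Since $x_j(e(\theta))\in\U(p,q)$, Lemma~\ref{kak}~(a) finishes the proof.
\end{proof}

\begin{cor}\label{tuples}
Let $m\ge2$. Call a tuple $(a_1,\dots,a_m)\in\U(p,q)^m$ \emph{good} if there is $C>0$ such that for every word $\gamma=a_{i_1}^{k_1}\cdots a_{i_n}^{k_n}$ with $k_j\ge1$, both $\chi(\gamma)$ and $\log\Vert\gamma\Vert_q$ differ from $\sum_jk_j\chi(a_{i_j})$ by at most $C\sum_j\log(1+k_j)$.
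\begin{enumerate}
\item[(a)] For any $g_1,\dots,g_m\in\U(p,q)$, the tuple $(g_1,R_\theta g_2R_\theta,\dots,R_\theta g_mR_\theta)$ is good for all $\theta$ outside a set of Hausdorff dimension zero.
\item[(b)] For any $a_1$, the tuple $(a_1,\dots,a_m)$ is good for almost every $(a_2,\dots,a_m)$.
\end{enumerate}
\end{cor}

\begin{proof}
For every tuple, the required upper bound on $\chi(\gamma)\le\log\Vert\gamma\Vert_q$ follows from Lemma~\ref{kak}~(b) and the submultiplicativity of the norm. It remains to bound $\chi(\gamma)$ from below.

(a) We use the alphabet consisting of the letters
\[
x_{1,k}(z)=g_1^k,\qquad x_{i,k}(z)=\big(D(z)g_iD(z)\big)^k\qquad(2\le i\le m,\ k\ge1),
\]
with $\omega(x_{i,k})$ proportional to $(1+k)^{-3}$. Condition (\ref{moment}) holds because $d(x_{i,k})\le2k$. Moreover $x_{i,k}(e(\theta))=a_i^k$, where $(a_i)$ is the tuple in the statement.

If $\gamma$ involves only $a_1$ there is nothing to prove. Otherwise we permute its syllables cyclically and merge adjacent powers of $a_1$, until no two cyclically consecutive syllables are both powers of $a_1$. This changes neither $\chi(\gamma)$ nor $\sum_jk_j\chi(a_{i_j})$, and it does not increase $\sum_j\log(1+k_j)$. The resulting word is admissible. The lower bound now follows from Theorem~\ref{general}, since
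\[
\log\Vert a_i^k\Vert_q\ge k\chi(a_i)\qquad\text{and}\qquad1+\log\frac1{\omega(x_{i,k})}=O\big(\log(1+k)\big).
\]

(b) The good tuples form a countable union of closed sets. The circle acts on $\U(p,q)^{m-1}$ by $(g_i)\mapsto(R_\theta g_iR_\theta)$, and this action preserves Haar measure because $\U(p,q)$ is unimodular. By (a), for every starting point almost all $\theta$ give a good tuple. Fubini's theorem gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem A]
Changing $o$ changes $H(o,\gamma o)$ by a bounded amount, so we may take each $o_i$ to be the centre of the ball. Apply Corollary~\ref{tuples}~(b) with $q=1$ in each factor, and use (\ref{dictionary}). This is legitimate because the projection $\U(p,1)\to\mathrm{PU}(p,1)$ has compact kernel and sends Haar measure to Haar measure.
\end{proof}

\begin{proof}[Proof of Theorem B]
We identify $\SL$ with $\mathrm{SU}(1,1)$. Up to a scalar of modulus one and the sign of $\theta$, the rotation matrix of angle $2\pi\theta$ becomes $R_\theta^2$. By Corollary~\ref{tuples}~(a) with $g_1=A$ and $g_2=\mathrm{Id}$, the pair $(A,B)$ is good for all $\theta$ outside a set of dimension zero. By part (b) it is also good for almost every $B\in\SL$.

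Let $(A,B)$ be good with constant $C_0$, and let $w$ be a product as in the theorem. We may assume that $B$ occurs in $w$, and after a cyclic permutation that $w$ begins with $B$. Then $w$ consists of $n\le2\varepsilon N$ syllables, whose exponents $k_j$ add up to $N$. The logarithm is concave and $n\log(1+N/n)$ increases with $n$, so
\[
\sum_j\log(1+k_j)\le n\log\Big(1+\frac Nn\Big)\le2\varepsilon N\log\Big(1+\frac1{2\varepsilon}\Big)\le2\varepsilon N\log\frac1\varepsilon .
\]
Since $\chi(B)\ge0$, we get
\[
\log\rho(w)\ge(1-\varepsilon)N\log\lambda-2C_0\,\varepsilon N\log\frac1\varepsilon .
\]
As $\log\frac1\varepsilon\ge\log2$, this is a bound of the required form.
\end{proof}

\begin{rmk}
The exceptional set in Theorem~B is residual, although it has dimension zero. Indeed, the angles for which a given constant $C$ works form a closed set, and this set has empty interior by Lemma~\ref{accident}.
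\end{rmk}

\section{The limit cone}\label{cone}

We will use two standard facts. First, almost every tuple in $G^m$ generates a free group. This is because $G$ is connected and contains non-abelian free groups, so that each non-trivial word defines a non-constant analytic map. Second, the map $g\mapsto g^N$ is analytic and is a local diffeomorphism near the identity, hence off a closed null set. It therefore sends sets of positive measure to sets of positive measure.

\begin{proof}[Proof of Theorem C]
The case $m=1$ is trivial. For $m\ge 2$, let $(a_1,\dots,a_m)$ generate a free group and satisfy the conclusion of Theorem~A. Then $\Gamma_N$ is free. For $\gamma=a_{i_1}^N\cdots a_{i_n}^N$ put $v:=N\sum_jL(a_{i_j})\in\mathcal C$. The vectors $L(a_i)$ are non-zero and lie in $\RR^r_{\ge0}$, so $\Vert v\Vert\ge cNn$ for a constant $c>0$ depending only on the tuple. By Theorem~A,
\[
\Vert L(\gamma)-v\Vert\le Cn\log(1+N).
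\]
For large $N$ this gives $\Vert L(\gamma)\Vert\ge cNn/2$, so $\Gamma_N$ is undistorted. It also gives
\[
\Big\Vert\frac{L(\gamma)}{\Vert L(\gamma)\Vert}-\frac v{\Vert v\Vert}\Big\Vert\le\frac{2C\log(1+N)}{cN}.
\]
Finally, for positive integers $k_1,\dots,k_m$, Theorem~A shows that
\[
\lim_{t\to\infty}\frac1{tN}\,L\big(a_1^{tNk_1}\cdots a_m^{tNk_m}\big)=\sum_{i=1}^mk_iL(a_i).
\]
The half-lines spanned by these vectors are dense in $\mathcal C$, so $\mathcal C\subset\ell_{\Gamma_N}$.
\end{proof}

From here on $G=\PSL^r$.

\begin{proof}[Proof of Theorem D]
For almost every tuple in $\mathcal U$ the elliptic components have infinite order, so that the $N$-th powers again form a tuple in $\mathcal U$. By Theorem~C there are $N$ and a set of positive measure in $\mathcal U$ on which these powers generate an undistorted semigroup. The image of this set under the power map has positive measure.

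We next prove meagreness. For fixed $c>0$, the tuples with $\Vert L(\gamma)\Vert\ge cn$ for all words $\gamma$ of length $n$ form a closed set. It suffices to show that the tuples generating a distorted semigroup are dense in $\mathcal U$. By Lemma~\ref{accident}, an arbitrarily small change of the first component of $a_2$ makes $\gamma_n:=a_2^ka_1^n$ elliptic in the first factor, for some $k$ and all large $n$. In the other factors $a_1$ is elliptic, so the components of $\gamma_n$ stay bounded there. Hence $L(\gamma_n)$ is bounded, and the semigroup is distorted.

Almost every tuple in $\mathcal U$ is free. The vectors $L(a_i)$ span $\RR^r_{\ge0}$, so the last argument in the proof of Theorem~C, with $N=1$, shows that almost every tuple has limit cone $\RR^r_{\ge0}$.

For the density of the projections it suffices to omit one factor, say the $i$-th. Let $S$ be the closure of the projected semigroup. For almost every tuple, the rotation angles of the $r-1$ elliptic components of $a_i$ are rationally independent of each other and of $2\pi$. Then $S$ contains the product $K=\prod_{j\ne i}K_j$ of the full rotation groups around their centres. Every $g$ in the subproduct satisfies $g^{-1}\in KgK$, so $S$ is a group. For $j\ne i$ it contains $K_j$ and the conjugate of $K_j$ by $a_j$. This conjugate is a different rotation group in the $j$-th factor, because $a_j$ is hyperbolic there. As $K_j$ is a maximal subgroup of $\PSL$, the group $S$ contains the $j$-th factor.
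\end{proof}

\begin{proof}[Proof of Theorem E]
Consider the open set of pairs $(a,b)\in G^2$ such that $a$ is hyperbolic in the first two factors and elliptic in the others, while $b$ is elliptic in the first two factors and hyperbolic in the others. Since $r\ge3$, we have $L(b)\neq0$. The cone spanned by $L(a)$ and $L(b)$ does not contain the basis vector $e_2=(0,1,0,\dots,0)$.

Using Theorem~C and the power map, we find a set of positive measure of such pairs whose limit cone does not contain $e_2$. After removing a null set, we may assume that in the second factor no positive power of $b$ sends the attractive fixed point of $a$ to the repulsive one.

Let $(a,b)$ be one of these pairs. By Lemma~\ref{accident} there is $b'$ arbitrarily close to $b$, differing from it only in the first factor, and there is $k\ge1$ such that $\gamma_n:=b'^ka^n$ satisfies
\[
l_1(\gamma_n)=0,\qquad l_2(\gamma_n)=n\,l_2(a)+O(1)
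\]
for large $n$. For $j\ge3$ the numbers $l_j(\gamma_n)$ are bounded, since $a$ is elliptic in these factors. So $e_2$ belongs to the limit cone of the semigroup generated by $a$ and $b'$. Limit cones are closed, so this proves discontinuity at $(a,b)$.

For the second statement let $A\in\SL$ be hyperbolic with spectral radius $\lambda$, and let $B\in\SL$ be elliptic and satisfy the conclusion of Theorem~B. Choose $\varepsilon\in(0,\frac12]$ with $C\varepsilon\log\frac1\varepsilon\le\frac12\log\lambda$, and let $t\ge\lambda^{1/(2\varepsilon)}$. Consider a product of $N$ factors $A$ and $tB$. If at most $\varepsilon N$ of them equal $tB$, then its spectral radius is at least $\lambda^{N/2}$ by Theorem~B. Otherwise its spectral radius is at least $t^{\varepsilon N}\ge\lambda^{N/2}$. So the lower spectral radius of $(A,tB)$ is at least $\sqrt\lambda>1$.

On the other hand, Lemma~\ref{accident} provides $B'$ arbitrarily close to $B$ and $k\ge1$ with $\rho\big((tB')^kA^n\big)=t^k$ for all large $n$. So the lower spectral radius of $(A,tB')$ is at most $1$. Hence all pairs $(sA,stB)$ with $s>0$ are points of discontinuity. By Fubini's theorem they contain a set of positive measure in $\mathrm{GL}_2^+(\RR)^2$.
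\end{proof}

\end{document}
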